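\documentclass[a4paper,reqno,11pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\p}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\bN}{\mathbf{N}}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\GL}{GL}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Fat points in high dimension]{An Alexander--Hirschowitz theorem for all multiplicities in high dimension}
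\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
General points of multiplicity at most $m$ in $\p^n$ are conjectured to impose, with few exceptions, the expected number of conditions on forms of degree $d\ge 2m-1$. They can fail to do so in degree $2m-2$. We prove that this threshold is asymptotically correct as $n/m$ grows, uniformly in $m$ and in the number of points: it is enough that $n\ge 4\cdot10^6\,m$ and $d\ge 2m-1+15m/\log(n/m)$. The result holds on every product of projective spaces whose largest factor satisfies these bounds, provided the other degrees are at least $m-1$. It follows from a numerical criterion, obtained by spreading each fat point over several Segre--Veronese varieties. As an application, the Fr\"oberg--Iarrobino conjecture for $e$-th powers of linear forms holds up to degree $(2-o(1))e$ when $n/e\to\infty$.
\end{abstract}

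\maketitle

\section{Introduction}

The \emph{interpolation problem} asks for the dimension of the linear system $\LL_n^d(m_1,\dots,m_r)$ of forms of degree $d$ on $\p^n$ having multiplicity at least $m_1,\dots,m_r$ at $r$ general points. The system is \emph{special} when it is larger than a count of conditions predicts. For double points, Terracini's Lemma identifies this problem with the classification of defective Veronese varieties, and the answer is known \cite{AH95}.

\begin{theorem}[Alexander--Hirschowitz]\label{thm:AH}
The system $\LL_n^d(2^r)$ is special exactly when $d=2$ and $2\le r\le n$, or when $(n,d,r)$ is one of $(2,4,5)$, $(3,4,9)$, $(4,3,7)$, $(4,4,14)$.
\end{theorem}

One would like to extend Theorem \ref{thm:AH} to other varieties and to other multiplicities. In the first direction, Galuppi and Oneto \cite{GO} treated double points on products of two projective spaces in degrees at least three. The case of more factors was then settled by Abo, Brambilla, Galuppi and Oneto \cite{ABGO} and by Ballico \cite{Bal}.

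The second direction is much less understood, although higher multiplicities already enter the proof in \cite{GO} through collisions of double points. If $n\ge2$ and $m\le d\le 2m-2$, then two $m$-fold points give a special system, because they impose dependent conditions on the line joining them. The Fr\"oberg--Iarrobino conjecture \cite{Iar,Cha} predicts that, with few exceptions, speciality disappears as soon as $d\ge 2m-1$. Alexander and Hirschowitz \cite{AH00} proved non-speciality for $d$ sufficiently large in terms of $n$ and $m$, and there are precise results for small multiplicities in $\p^2$ and $\p^3$; see for instance \cite{DJ,BBCS}. The recent proofs of Nagata's conjecture and of the eventual maximality of multipoint Seshadri constants \cite{OAI1,OAI2} concern a fixed variety, and give asymptotic information rather than exact dimensions. In this paper we consider large dimension, which is the natural range for tensors, and we get arbitrarily close to the conjectured threshold.

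We write $\LL_\bn^\bd(m_1,\dots,m_r)$ for the analogous system in multidegree $\bd=(d_1,\dots,d_k)$ on $\p^{n_1}\times\dots\times\p^{n_k}$. The case $k=1$ is allowed throughout, and logarithms are natural.

\begin{theorem}\label{thm:main}
Let $m\ge2$ and $n_1\ge n_2\ge\dots\ge n_k$. Assume that
\[
n_1\ge 4\cdot 10^6\,m,\qquad d_1\ge 2m-1+\frac{15\,m}{\log(n_1/m)},\qquad d_2,\dots,d_k\ge m-1.
\]
Then $\LL_\bn^\bd(m_1,\dots,m_r)$ is non-special for every $r$ and all $m_1,\dots,m_r\le m$.
\end{theorem}

On $\p^n$, therefore, every degree $d\ge 3m-1$ works when $n\ge4\cdot10^6m$. For each $\varepsilon>0$, every degree $d\ge(2+\varepsilon)m$ works when $n\ge C_\varepsilon m$, with $C_\varepsilon$ independent of $m$. The constant $2$ cannot be lowered, by the example of two points. The bound on $d_2,\dots,d_k$ is already needed for a single $m$-fold point to impose independent conditions. We do not prove the full conjecture: degrees very close to $2m-1$ are not covered, nor are dimensions that are small compared with $m$. We have not optimized the constants.

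There are two established ways to approach such a statement. The first is the differential Horace method \cite{AH95,AH00}, which moves points to a hyperplane and lowers the degree. Near the threshold, it soon reaches degrees in which the systems are special. The second is the stationarity argument of \AA dlandsvik \cite{Adl}, Nenashev \cite{Nen}, and Taveira Blomenhofer and Casarotti \cite{TBC}. For equal fat points of length $D$, it gives the expected dimension except for about $D$ values of $r$. These values surround the critical one, so the hardest cases are left out.

Our approach is to split the variables of $\p^{n_1}$ into two halves. The space of forms breaks into $d_1+1$ \emph{slices}, each of which is a Segre--Veronese system of the same total degree. Under a weighted degeneration, every fat point is distributed among the slices. Its traces resemble the layers used in the differential Horace method, and the use of weights is in the spirit of \cite{SS,Dum,Dra}. We arrange that each slice receives many fat points of \emph{all} smaller multiplicities. For such a collection the stationarity argument loses nothing, because the small points fill the gap left by the large ones. This leads to the following criterion.

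\begin{theorem}\label{thm:criterion}
Let $m\ge 2$, and set $\nu=n_1+\dots+n_k$, $p=\lfloor (n_1-1)/2\rfloor$ and $D=\binom{\nu+m-1}{m-1}$. Assume that
\begin{enumerate}
\item $n_1\ge4\cdot10^6\,m$,
\item $d_1\ge 2m-1$ and $d_2,\dots,d_k\ge m-1$, and
\item $\displaystyle\binom{p+d_1}{d_1}\prod_{i=2}^k\binom{n_i+d_i}{d_i}\ge 20\cdot3^m\,m^2\,d_1^2\,\nu\,D^2$.
\end{enumerate}
Then $\LL_\bn^\bd(m_1,\dots,m_r)$ is non-special for every $r$ and all $m_1,\dots,m_r\le m$.
\end{theorem}

By apolarity, fat points correspond to powers of linear forms, and every nonzero form degenerates to such a power. Hence Theorem \ref{thm:main} computes the Hilbert function of many ideals.

\begin{corollary}\label{cor:ideals}
Let $e\ge1$, $n\ge4\cdot10^6\,e$ and $\theta=15/\log(n/e)$. Let $f_1,\dots,f_r\in\C[x_0,\dots,x_n]$ be arbitrary nonzero forms of degree $e$. Let $I=(g_1f_1,\dots,g_rf_r)$, where $g_1,\dots,g_r\in\GL_{n+1}$ are general. Then
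\[
\dim I_d=\min\left\{\binom{n+d}{n},\ r\binom{n+d-e}{n}\right\}\qquad\text{for }\ e\le d\le e-1+\frac{e}{1+\theta}.
\]
\end{corollary}

Koszul relations appear in degree $2e$, so the range is asymptotically optimal for this formula. In this range, the corollary proves the Fr\"oberg--Iarrobino conjecture on powers of general linear forms and Nicklasson's conjecture \cite{Nic} on powers of general forms, for every number of generators. For recent work on Fr\"oberg's conjecture and on powers of forms, see \cite{BDL,DH}.

In terms of additive decompositions, our result reads as follows. Let $(n,d,m)$ satisfy the hypotheses of Theorem \ref{thm:main} with $k=1$. Set $R=\binom{n+d}{n}/\binom{n+m-1}{n}$ and fix general linear forms $L_1,\dots,L_r$.
\begin{itemize}
\item If $r\ge R$, then every form of degree $d$ equals $\sum_{i=1}^rL_i^{d-m+1}G_i$ for some forms $G_i$ of degree $m-1$.
\item If $r\le R$, then the $G_i$ are determined by the sum.
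\end{itemize}

\subsection*{Structure of the paper}
Section \ref{sec:basics} contains the stationarity argument and the degeneration. In Section \ref{sec:proof} we prove the results above, assuming that the points can be distributed suitably among the slices. The distribution is constructed in Section \ref{sec:integers}, starting from a solution in real numbers which is found in Section \ref{sec:reals}. The numerical estimates are gathered in Appendix \ref{app}.

\section{Basics and background}\label{sec:basics}

We work over $\C$ and regard linear systems as vector spaces.

\subsection{Linear systems with fat base points}
The following notation is used in the rest of the paper.

\begin{notation}
We set $n=n_1$, $d=d_1$ and $Y=\p^{n_2}\times\dots\times\p^{n_k}$, which is a point if $k=1$. We always assume $m\ge2$ and hypotheses (1) and (2) of Theorem \ref{thm:criterion}. Let $V$ be the space of forms of multidegree $\bd$, and let $N=\dim V$. A fat point of multiplicity $a+1$ has length $D_a=\binom{\nu+a}{a}$, so $D=D_{m-1}$. We put $q=n-1-p$. Note that
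\begin{equation}\label{eq:pq}
q\ge p\ge 1400^2\,m\qquad\text{and}\qquad n+m\le 3p.
\end{equation}
\end{notation}

A system $\LL_\bn^\bd(m_1,\dots,m_r)$ is \textbf{non-special} if its dimension is $\max\{0,N-\sum_iD_{m_i-1}\}$.

\subsection{General translates of subspaces}
Let $G$ be a connected algebraic group and let $U$ be an irreducible $G$-module. \textbf{General translates} of subspaces $W_1,\dots,W_s\subset U$ are the subspaces $g_iW_i$, for a general $(g_1,\dots,g_s)\in G^s$. The next lemma is the stationarity argument of \cite{Adl,Nen,TBC}, for subspaces that need not be translates of one another.

\begin{lemma}\label{lem:stationarity}
Let $W$ be the sum of general translates of subspaces $W_1,\dots,W_s$ of dimension at most $D$. Let $W_0$ be a subspace of dimension $\delta$. If a general translate of $W_0$ meets $W$ nontrivially, then $\codim W\le(\delta-1)D$.
\end{lemma}

\begin{proof}
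Acting by $G$, we may keep $W_0$ fixed. For $g\in G^s$, put $W(g)=\sum g_iW_i$ and $J(g)=W(g)\cap W_0$.

Suppose first that, for every $i$, adding one more general translate of $W_i$ does not enlarge $J(g)$. Then $J(g)$ is unchanged when $g_i$ is replaced by another general element, since both intersections equal the one obtained by using the two translates together. Hence $J(g)$ is a fixed nonzero subspace $J$ for general $g$. The inclusion $J\subset W(g)$ extends to the open set of all $g$ for which $\dim W(g)$ is maximal. This set is stable under the diagonal action of $G$, so on it $W(g)$ contains all translates of $J$. By irreducibility, $W=U$.

In general, keep adding general translates of the $W_i$ as long as one of them enlarges the intersection with $W_0$. This stops after at most $\delta-1$ steps, and the sum is then $U$.
\end{proof}

\begin{definition}
A list of subspaces of dimension at most $D$ is \textbf{rich} if, for every $\delta\in\{2,\dots,D\}$, the dimensions of its members of dimension less than $\delta$ add up to at least $\delta D$.
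\end{definition}

A rich list stays rich if we add further subspaces of dimension at most $D$.

\begin{lemma}\label{lem:rich}
If the dimensions of the members of a rich list add up to at most $\dim U$, then the sum of their general translates is direct.
\end{lemma}

\begin{proof}
Add the members in order of non-increasing dimension. When a member of dimension $\delta\ge1$ is added, the codimension of the sum of the previous ones is at least $\delta$ plus the total dimension of the smaller members. This exceeds $(\delta-1)D$, so the intersection is zero by Lemma \ref{lem:stationarity}.
\end{proof}

\subsection{Slices and traces}\label{sec:slices}
Call the coordinates of $\p^n$ $y_0,\dots,y_p,z_0,\dots,z_q$. Then $V=V_0\oplus\dots\oplus V_d$, where the \textbf{slice} $V_t$ consists of the forms of degree $t$ in $y$ and degree $d-t$ in $z$. It is a complete linear system on $Z=\p^p\times\p^q\times Y$, and its dimension is
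\begin{equation}\label{eq:Nt}
N_t=\binom{p+t}{t}\binom{q+d-t}{d-t}\prod_{i\ge2}\binom{n_i+d_i}{d_i}\ \ge\ \binom{p+d}{d}\prod_{i\ge2}\binom{n_i+d_i}{d_i}.
\end{equation}
The group $G=\GL_{p+1}\times\GL_{q+1}\times\prod_{i\ge2}\GL_{n_i+1}$ acts transitively on $Z$ and irreducibly on each $V_t^*$.

Fix a standard affine chart $Y^\circ$ of $Y$. Setting $y=w\cdot(1,u)$ and $z=(1,v)$, we identify an open subset of $\p^n\times Y$ with $\C^*\times Z^\circ$, where $Z^\circ=\A^p\times\A^q\times Y^\circ$. An element of $V$ becomes a function $\sum_tw^tf_t(\xi)$, with $f_t\in V_t$ and $\xi\in Z^\circ$.

A partial derivative on $Z^\circ$ has \textbf{type} $(i,j,l)$ if its orders in the three groups of variables are $i$, $j$ and $l$. There are $\alpha_i\beta_j\gamma_l$ derivatives of this type, where
\[
\alpha_i=\binom{p-1+i}{i},\qquad \beta_j=\binom{q-1+j}{j},
\]
and $\gamma_l$ is the number of monomials of degree $l$ in $\dim Y$ variables. We only consider types with $i+j+l\le m-1$. An index $t$ is \textbf{allowed} for the type $(i,j,l)$ if $i\le t\le d-j$. A derivative vanishes on $V_t$ if $t$ is not allowed for its type. The remaining derivatives, evaluated at a point $\xi$, are linearly independent in $V_t^*$, because $d_2,\dots,d_k\ge m-1$.

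Fix a strictly convex function $\lambda\colon\{0,\dots,d\}\to\R$ such that the slopes
\[
\sigma(t,t')=\frac{\lambda(t')-\lambda(t)}{t'-t},\qquad t<t',
\]
are pairwise distinct. A specific choice is made in Section \ref{sec:reals}. Given a real number $\sigma$, called a \textbf{speed}, the \textbf{weight} of the index $t$ is $\omega(t)=\lambda(t)-\sigma t$. The speed is \textbf{ordinary} if it is not one of the slopes, that is, if all weights are distinct.

\begin{definition}\label{def:trace}
Consider a point of multiplicity $a+1\le m$, with a position $\xi\in Z^\circ$ and an ordinary speed. For a type with $i+j+l\le a$, its \textbf{window} is the set of the
\[
s=a+1-i-j-l
\]
lightest allowed indices. The \textbf{trace} of the point on $V_t$ is the subspace of $V_t^*$ spanned by the derivatives at $\xi$ of all types whose window contains $t$.
\end{definition}

By convexity, windows are intervals. The dimensions of the traces of a point add up to $D_a$.

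The set $\mathcal S$ of types whose window contains a given $t$ is closed under lowering an entry. Indeed, this raises $s$ by one and creates at most one new allowed index. Therefore the trace is the annihilator of the forms lying in the ideal $\sum_{(i,j,l)\notin\mathcal S}\mathfrak m_1^i\mathfrak m_2^j\mathfrak m_3^l$, where $\mathfrak m_1,\mathfrak m_2,\mathfrak m_3$ are the pullbacks to $Z$ of the ideals of the three components of $\xi$. This description is $G$-equivariant. Hence \emph{the traces of points in general positions are general translates}, and Lemma \ref{lem:rich} applies to them.

\begin{example}
Let $k=1$ and $d=5$, and take a triple point. If the indices by increasing weight are $2,3,1,4,0,5$, then the traces on $V_2$, $V_3$ and $V_1$ are a triple, a double and a simple point of $\p^p\times\p^q$. If the order is $0,1,\dots,5$, then the trace on $V_t$, for $t\le 2$, consists of the derivatives with $i\le t$ and $j\le 2-t$.
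\end{example}

For $t<t'$, fix ordinary speeds $\sigma^-(t,t')<\sigma(t,t')<\sigma^+(t,t')$ with no other slope between them. For both speeds the lightest indices are those strictly between $t$ and $t'$. Next come $t,t'$ for $\sigma^-(t,t')$, and $t',t$ for $\sigma^+(t,t')$. Otherwise the two orders agree.

\begin{lemma}\label{lem:traces}
Consider a point of multiplicity $b+1\le m$.
\begin{enumerate}
\item Let $t<t'\le t+b+1$. Changing the speed from $\sigma^-(t,t')$ to $\sigma^+(t,t')$ moves from the trace on $V_t$ to the trace on $V_{t'}$ exactly the derivatives whose type satisfies
\[
i+j+l=b+1-(t'-t),\qquad i\le t,\qquad j\le d-t',
\]
and changes nothing else. If $t'=t+b+1$, then exactly one derivative moves. If $t'=t+1\le b$, then the number $Q_t$ of derivatives that move satisfies $1\le Q_t\le D$.
\item Let $0\le\mu\le b$. Give the point the speed $\sigma^-(t,t+b+1-\mu)$ if $t<d-b$, and the speed $\sigma^+(t-b-1+\mu,t)$ if $t\ge d-b$. Then its trace on $V_t$ is spanned by all derivatives of order at most $\mu$.
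\end{enumerate}
\end{lemma}

\begin{proof}
(1) A window can change only if $t$ and $t'$ are both allowed. They then occupy the places $t'-t$ and $t'-t+1$ among the allowed indices, so the window changes exactly when $s=t'-t$. If $t'=t+1\le b$, then the type $(0,b,0)$ moves, because $d\ge2b+1$.

(2) Let $t<d-b$, and consider a type for which $t$ is allowed. There are $\min\{b-\mu,d-j-t\}$ allowed indices lighter than $t$. Hence $t$ is in the window if and only if this minimum is at most $b-i-j-l$. Since $d-t>b$, this happens exactly when $i+j+l\le\mu$. If $t\ge d-b$, then $t>b$ and the argument is symmetric.
\end{proof}

\subsection{Degenerating the conditions}
Give each fat point a position $\xi$ and a speed $\sigma$. For a real number $\tau>0$, place the point at $(\tau^{-\sigma},\xi)$. Compose the conditions it imposes with the automorphism of $V$ that multiplies $V_t$ by $\tau^{\lambda(t)}$. This automorphism is the same for all points, so it does not affect the dimension of the linear system.

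\begin{lemma}\label{lem:limit}
As $\tau\to0$, the following are limits of conditions imposed by the point.
\begin{enumerate}
\item If the speed is ordinary, all elements of its traces.
\item If the multiplicity is $b+1$ and the speed is $\sigma(t,t+1)$ with $t<b$, all derivatives occurring on a given slice for both speeds $\sigma^\pm(t,t+1)$, together with
\[
\varphi_t(f_t)+\psi_t(f_{t+1})=0.
\]
Here $\varphi_t\colon V_t\to\C^{Q_t}$ and $\psi_t\colon V_{t+1}\to\C^{Q_t}$ evaluate at $\xi$ the $Q_t$ derivatives of Lemma \ref{lem:traces}(1).
\end{enumerate}
\end{lemma}

\begin{proof}
Use $w\partial_w$ as the derivative in the first coordinate. For a derivative $\partial$ of type $(i,j,l)$ and any polynomial $P$ of degree less than $s$, the point imposes the condition
\[
\sum_{t\text{ allowed}}P(t)\,\tau^{\omega(t)}\,\partial f_t(\xi)=0.
\]
Let $t_0$ be in the window. Choose $P$ with value $1$ at $t_0$ and $0$ on the rest of the window, and divide by $\tau^{\omega(t_0)}$. All other surviving terms have larger weight, so the limit is $\partial f_{t_0}(\xi)=0$. This proves (1).

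In (2), the indices $t$ and $t+1$ are the two lightest, and no other two weights are equal. The same argument applies unless $s=1$ and both indices are allowed. In that case $P=1$ gives the limit $\partial f_t(\xi)+\partial f_{t+1}(\xi)=0$.
\end{proof}

We call these the \textbf{limit conditions}. If their only common solution is zero, then by semicontinuity the linear system with general base points is zero.

\section{Non-speciality via weighted degenerations of fat points}\label{sec:proof}

In this section we prove the results stated in the introduction. We rely on the following proposition, whose proof occupies Sections \ref{sec:integers} and \ref{sec:reals}. Once ordinary speeds are assigned, the \textbf{load} $\ell_t$ is the sum of the dimensions of all traces on $V_t$. We set
\[
e_t=\sum_{t'\le t}(N_{t'}-\ell_{t'}),\qquad e_{-1}=0.
\]

\begin{proposition}\label{pro:distribution}
Under the hypotheses of Theorem \ref{thm:criterion}, consider points of multiplicity at most $m$ whose total length lies in $[N,N+D)$. There exist a function $\lambda$, an integer $b\in\{0,\dots,m-1\}$ and an assignment of ordinary speeds with the following properties.
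\begin{enumerate}
\item $\ell_t=N_t$ for $t>b$.
\item $0\le e_t<Q_t$ for $0\le t<b$.
\item Among the points of multiplicity $b+1$, there is a point $P_t$ of speed $\sigma^+(t,t+1)$ for each $t<b$, and a set $\Sigma_t$ of $2D$ points of speed $\sigma^-(t,t+b+1)$ for each $t\le b$. All these points are distinct.
\item On each slice, the traces of the points not listed in (3) form a rich list.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
It is enough to prove that the system is zero whenever the total length lies in $[N,N+D)$. Indeed, from a longer scheme we can remove points until we reach this range. A shorter scheme can be completed by simple points to length exactly $N$, and then all conditions are independent.

Choose general positions, and speeds as in Proposition \ref{pro:distribution}. Then change the speed of each $P_t$ to $\sigma(t,t+1)$. Let $(f_0,\dots,f_d)$ satisfy the limit conditions. On a slice with $t>b$, the traces form a rich list of total dimension $N_t$. Hence $f_t=0$ by Lemma \ref{lem:rich}.

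For $t\le b$, we consider two lists of subspaces of $V_t^*$.
\begin{itemize}
\item $\mathcal A_t$ consists of the traces of all points outside $\Sigma_t$, computed with the speeds of Proposition \ref{pro:distribution}.
\item If $t<b$, then $\mathcal B_t$ is the same list, except that the trace of $P_t$ is computed with speed $\sigma^-(t,t+1)$. This adds the conditions $\varphi_t=0$.
\end{itemize}
Both lists are rich. By (1), we have $-D<e_b\le0$. Together with (2) and $Q_t\le D$, this shows that the two numbers
\begin{equation}\label{eq:kernels}
e_t-e_{t-1}+2D\qquad\text{and}\qquad e_t-e_{t-1}+2D-Q_t\quad(t<b)
\end{equation}
are positive. They equal $N_t$ minus the total dimension of $\mathcal A_t$ and of $\mathcal B_t$, respectively. By Lemma \ref{lem:rich}, they are the dimensions of the subspaces of $V_t$ annihilated by these lists.

Let $K_t\subset V_0\oplus\dots\oplus V_t$ be defined by those limit conditions which involve only $f_0,\dots,f_t$, and let $K_{-1}=0$.

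\begin{claim}\label{claim}
For $0\le t\le b$ we have $\dim K_t\le\max\{e_t,0\}$. If $t<b$, then the map $(f_0,\dots,f_t)\mapsto\varphi_t(f_t)$ is injective on $K_t$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim}]
Both assertions are open conditions on the positions, and we argue by induction on $t$. For a point of $\Sigma_t$, the window of the type $(0,0,0)$ is $[t,t+b]$. So the point has no trace on $V_0,\dots,V_{t-1}$, and by Lemma \ref{lem:traces}(2) its trace on $V_t$ is a simple point. Let $K_t'\supset K_t$ be obtained by omitting the conditions coming from $\Sigma_t$. It does not depend on the positions of the points of $\Sigma_t$.

The kernel of the projection $K_t'\to K_{t-1}$ is the subspace of $V_t$ annihilated by $\mathcal A_t$. Indeed, once $f_{t-1}=0$, the mixed condition of $P_{t-1}$ becomes $\psi_{t-1}(f_t)=0$. Hence \eqref{eq:kernels} and the bound $\dim K_{t-1}\le e_{t-1}$ give
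\[
\dim K_t'\le e_t+2D.
\]
In the same way, if $t<b$, then $\mathcal B_t$ gives
\[
\dim\big(K_t'\cap\{\varphi_t(f_t)=0\}\big)\le e_t+2D-Q_t<2D.
\]

The projection $K_t'\to V_t$ is injective. This is clear for $t=0$. For $t>0$, if $f_t=0$ then $\varphi_{t-1}(f_{t-1})=0$, and the induction hypothesis applies. Thus $K_t'$ is a linear system on $Z$, and $K_t$ is obtained from it by imposing $2D$ general simple points. Both assertions follow.
\end{proof}

Since $e_b\le0$, we get $K_b=0$. So the limit conditions have no nonzero solution.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The first two hypotheses of Theorem \ref{thm:criterion} hold by assumption, and the third one is Lemma \ref{lem:numerical}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ideals}]
The stated value is an upper bound for $\dim I_d$. The closure of the $\GL_{n+1}$-orbit of a nonzero form of degree $e$ contains all $e$-th powers of linear forms. By semicontinuity, we may therefore assume that $I=(L_1^e,\dots,L_r^e)$ for general linear forms $L_i$. Put $m=d-e+1$. By apolarity \cite{EI}, the codimension of $I_d$ equals $\dim\LL_n^d(m^r)$. The case $m=1$ is clear. Otherwise $2\le m\le e/(1+\theta)$, so $n\ge4\cdot10^6m$ and
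\[
d=e+m-1\ge 2m-1+\theta m\ge2m-1+\frac{15m}{\log(n/m)}.
\]
Hence Theorem \ref{thm:main} applies.
\end{proof}

\section{Distributing the points among the slices}\label{sec:integers}

In this section we prove Proposition \ref{pro:distribution}. Let $\bN=(N_0,\dots,N_d)$, and for $y\in\R^{d+1}$ set
\[
\|y\|=\max_t\frac{|y_t|}{N_t}.
\]
Let $\ell^a(\sigma)\in\mathbb Z^{d+1}$ be the vector of the dimensions of the traces of a point of multiplicity $a+1$ and ordinary speed $\sigma$. If fractional numbers of points are permitted, then any load close to $\bN$ can be achieved. The precise statement, proved in Section \ref{sec:reals}, is the following.

\begin{proposition}\label{pro:real}
There exist a function $\lambda$ and ordinary speeds $\sigma_0,\dots,\sigma_d$ with the following property. For every $0\le a\le m-1$ and every $y\in\R^{d+1}$ with $\|y-\bN\|\le\frac1{10}$, there are real numbers $x_c\ge0$ such that $\sum_cx_c\,\ell^a(\sigma_c)=y$.
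\end{proposition}

\begin{proof}[Proof of Proposition \ref{pro:distribution}]
Let $r_a$ be the number of points of multiplicity $a+1$, and choose $b$ with $r_bD_b\ge N/m$. Set
\[
B_0=\left\lceil\frac{3^m\nu D^2}{D_b}\right\rceil,\qquad B=B_0+3mdD.
\]

\emph{The reserve.} For each pair $t<t'\le t+b+1$, we plan to give $B$ points of multiplicity $b+1$ the speed $\sigma^-(t,t')$, and $B$ further such points the speed $\sigma^+(t,t')$. We call these points the reserve, and write $g$ for their load vector. There are at most $dm$ pairs, and
\[
BD_b\le3^m\nu D^2+D+3mdD^2\le3^m\nu dD^2.
\]
So $g_t\le2\cdot3^mmd^2\nu D^2$ for all $t$. By \eqref{eq:Nt} and hypothesis (3) of Theorem \ref{thm:criterion}, we obtain
\[
\|g\|\le\frac1{10m}\le\frac1{10}\cdot\frac{r_bD_b}{N}.
\]

\emph{The other points.} After scaling, Proposition \ref{pro:real} expresses $\frac{r_bD_b}{N}\bN-g$ as a non-negative combination of the vectors $\ell^b(\sigma_c)$. Adding up coordinates, we see that the sum of the coefficients is $r_b$ minus the size of the reserve. In particular, there are enough points to form the reserve. For $a\ne b$, we likewise express $\frac{r_aD_a}{N}\bN$ in terms of the $\ell^a(\sigma_c)$, with non-negative coefficients of sum $r_a$.

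For each $a$, round the coefficients up or down to integers, preserving their sum, and assign speeds accordingly. The resulting loads satisfy
\begin{equation}\label{eq:error}
\sum_t|\ell_t-N_t|\le m(d+1)D+D\le2mdD.
\end{equation}

\emph{Corrections.} We now switch reserve points between the two speeds of a pair, using Lemma \ref{lem:traces}(1). For $t=d,d-1,\dots,b+1$ in turn, use the pair $(t-b-1,t)$ to make $\ell_t=N_t$. This is possible because each switch transfers exactly one unit of load, in the direction we choose. The left-hand side of \eqref{eq:error} does not increase, so each pair needs at most $2mdD$ switches. This gives (1).

Next, for $t<b$, a switch in the pair $(t,t+1)$ changes $e_t$ by $\pm Q_t$ and leaves every other $e_{t'}$ unchanged. Since $|e_t|\le2mdD$, at most $2mdD$ switches bring $e_t$ into $[0,Q_t)$. This gives (2).

Each pair has been used in at most one of these operations. So each speed of the reserve still has at least $B_0+mdD\ge B_0+2D+1$ points. Select the $P_t$ and the $\Sigma_t$ among them. This gives (3), and leaves at least $B_0$ points at every speed of the reserve.

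\emph{Richness.} Fix a slice $V_t$. Let $\delta_\mu$ be the dimension of the subspace of $V_t^*$ spanned by the derivatives of order at most $\mu$ at a point. By Lemma \ref{lem:traces}(2), the remaining points give at least $B_0$ traces of dimension $\delta_\mu$ for every $\mu\le b$.

We have $\delta_0=1$ and $\delta_\mu\le\delta_{\mu+1}\le\nu\delta_\mu$, since $\dim Z=\nu-1$. Moreover, $t$ or $d-t$ is at least $b$, so by \eqref{eq:pq}
\[
\delta_b\ge\binom{p+\dim Y+b}{b}\ge\frac{D_b}{3^b}.
\]
Let $2\le\delta\le D$. If $\delta>\delta_b$, then the traces of dimension $\delta_b$ contribute $B_0\delta_b\ge D^2\ge\delta D$. Otherwise $\delta_\mu<\delta\le\delta_{\mu+1}$ for some $\mu<b$, and the traces of dimension $\delta_\mu$ contribute $B_0\delta_\mu\ge\nu D\delta_\mu\ge\delta D$. This gives (4).
\end{proof}

\section{Balancing the loads over the real numbers}\label{sec:reals}

It remains to prove Proposition \ref{pro:real}. The estimates in this section use only that $p$ and $q$ are both at least $1400^2m$. They are therefore invariant under the \emph{symmetry} that exchanges $p$ with $q$, $i$ with $j$, and $t$ with $d-t$.

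We first choose the weights. Start from the strictly convex function $\lambda(t)=(2m+3)^{|t-d/2|}$. For $c\le d/2-m$, put $A=\lambda(c)-\lambda(c+1)$ and $\sigma_c=-2A$. For this speed,
\[
A\le\omega(t+1)-\omega(t)<2A\quad(c\le t<c+m),\qquad \omega(c-1)-\omega(c)=(2m+1)A\quad(c\ge1).
\]
Hence the lightest indices are $c,c+1,\dots,c+m$, in this order. For $c\ge d/2+m$, choose $\sigma_c$ symmetrically, so that the lightest indices are $c,c-1,\dots,c-m$. For the remaining $c$, choose any $\sigma_c$ for which $c$ is the unique lightest index. Finally, perturb $\lambda$ and the $\sigma_c$ slightly, preserving these properties, so that the slopes are distinct and the speeds are ordinary.

Fix $a\le m-1$. For the speed $\sigma_c$, the lightest allowed index of a type $(i,j,l)$ is the point of $[i,d-j]$ nearest to $c$. We call it the \textbf{center} of the window. Write the matrix with columns $\ell^a(\sigma_c)$ as $T+E$. Here $T$ counts the types with $i+j+l=a$, whose window is just the center, and $E$ counts the other types. Both matrices have non-negative entries. Absolute values of vectors, and inequalities between vectors, are taken coordinatewise.

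\begin{proof}[Proof of Proposition \ref{pro:real}]
By Lemma \ref{lem:T} below, $T$ is invertible, $x^0=T^{-1}\bN$ is positive, and $T|T^{-1}z|\le4\|z\|\,\bN$ for every $z$. Lemma \ref{lem:E} then gives $\|ET^{-1}z\|\le\frac1{10}\|z\|$. Hence the equation $z+ET^{-1}z=y$ has a solution. It satisfies
\[
\|z-\bN\|\le\tfrac1{10}+\tfrac1{10}\big(1+\|z-\bN\|\big),
\]
so $\|z-\bN\|\le\frac29$. The vector $x=T^{-1}z$ solves $(T+E)x=y$. By Lemma \ref{lem:T} again, $|x-x^0|\le\frac89x^0$, so $x$ is positive.
\end{proof}

\begin{lemma}\label{lem:T}
The matrix $T$ is invertible, the vector $x^0=T^{-1}\bN$ has positive entries, and $|T^{-1}z|\le4\|z\|\,x^0$ for every $z\in\R^{d+1}$.
\end{lemma}

\begin{proof}
For $0\le i\le a$, let $h_i=\sum_{j+l=a-i}\alpha_i\beta_j\gamma_l>0$ and $H_i=h_0+\dots+h_i$. Put $X_t=x_0+\dots+x_t$ and $X_{-1}=0$. Every interval $[i,d-j]$ under consideration has $i\le a<d-a\le d-j$. Hence the system $Tx=z$ splits into three independent blocks.

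For $t\le a$, the equations are
\begin{equation}\label{eq:triangular}
H_tx_t+h_tX_{t-1}=z_t.
\end{equation}
They are triangular, and summing them gives $H_tX_t=z_0+\dots+z_t$. By Lemma \ref{lem:hazard}, for $1\le t\le a$,
\[
h_t|X_{t-1}|\le\|z\|\,\frac{h_t(N_0+\dots+N_{t-1})}{H_{t-1}}\le\frac35\|z\|N_t.
\]
So \eqref{eq:triangular} gives $H_t|x_t|\le\frac85\|z\|N_t$ for $0\le t\le a$. For $z=\bN$ it also gives $H_tx^0_t\ge\frac25N_t$. This proves the statement for the first block.

For $a<t<d-a$, the equations are $H_ax_t=z_t$ and the statement is clear. The block $t\ge d-a$ is symmetric to the first.
\end{proof}

\begin{lemma}\label{lem:E}
If $x\ge0$, then $\|Ex\|\le\frac1{40}\|Tx\|$.
\end{lemma}

\begin{proof}
Set $\eta=\frac1{280}$. Fix a speed $\sigma_c$ and a type $(i,j,l)$ with $\kappa=a-i-j-l\ge1$. Let $[t_0,t_0+\kappa]$ be its window and $t^*$ the center. Define
\[
i^*=i+(t^*-t_0),\qquad j^*=j+(t_0+\kappa-t^*).
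\]
Then $i^*+j^*+l=a$ and $t^*\in[i^*,d-j^*]\subset[i,d-j]$. So the type $(i^*,j^*,l)$ is counted by $T$, and its center is $t^*$ as well. We claim that every $t$ in the window satisfies
\begin{equation}\label{eq:compare}
\frac{\alpha_i\beta_j}{N_t}\le\eta^\kappa\,\frac{\alpha_{i^*}\beta_{j^*}}{N_{t^*}}.
\end{equation}

The ratio $\alpha_i\beta_j/(\alpha_{i^*}\beta_{j^*})$ is a product of $\kappa$ factors of the form $\alpha_h/\alpha_{h+1}$ or $\beta_h/\beta_{h+1}$, with $h<m$. Each of them is at most $\eta$ by Lemma \ref{lem:step}. This settles the case $t=t^*$. By symmetry, we may now assume that $t<t^*$.

If $c\le d/2-m$, then by the choice of $\sigma_c$ every window begins at its center. So we must have $c>d/2-m$. Hence $t^*\ge\min\{c,d-j\}>d/2-m$, and $t>d/2-2m$. Moreover, $i\le t$ and $t^*-t\le i^*-i$. For $0\le u<t^*-t$, we can therefore pair the factor $\alpha_{i+u}/\alpha_{i+u+1}$ with $N_{t+u+1}/N_{t+u}$. By Lemma \ref{lem:step}, each of these products is still at most $\eta$. This proves \eqref{eq:compare}.

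Now fix $t$. Multiply \eqref{eq:compare} by $\gamma_lx_c$, and sum over all $c$ and all types counted by $E$ whose window contains $t$. For given $c$ and $\kappa$, a type $(i^*,j^*,l)$ arises from at most $\kappa+1$ types $(i,j,l)$. Also $|t^*-t|\le\kappa$. Therefore
\[
\frac{(Ex)_t}{N_t}\le\sum_{\kappa\ge1}(\kappa+1)(2\kappa+1)\eta^\kappa\,\|Tx\|\le7\eta\,\|Tx\|=\frac{\|Tx\|}{40}.\qedhere
\]
\end{proof}

\appendix
\section{Arithmetic computations}\label{app}

We use the identities
\[
\frac{\alpha_i}{\alpha_{i+1}}=\frac{i+1}{p+i},\qquad\frac{\beta_j}{\beta_{j+1}}=\frac{j+1}{q+j},\qquad\frac{N_{t+1}}{N_t}=\frac{p+t+1}{t+1}\cdot\frac{d-t}{q+d-t}.
\]
The first two lemmas remain true under the symmetry of Section \ref{sec:reals}.

\begin{lemma}\label{lem:hazard}
With the notation of the proof of Lemma \ref{lem:T}, we have $N_{t'}h_t\le\frac35N_th_{t'}$ for $0\le t'<t\le a$.
\end{lemma}

\begin{proof}
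For $1\le t\le a'\le a$,
\begin{align*}
\frac{N_{t-1}}{N_t}\cdot\frac{\alpha_t\beta_{a'-t}}{\alpha_{t-1}\beta_{a'-t+1}}
&=\frac{p+t-1}{p+t}\cdot\frac{q+d-t+1}{d-t+1}\cdot\frac{a'-t+1}{q+a'-t}\\
&\le\frac{a'-t+1}{q}+\frac{a'-t+1}{d-t+1}\le\frac aq+\frac ad\le\frac35.
\end{align*}
Multiplying such inequalities, we get $N_{t'}\alpha_t\beta_{a'-t}\le\frac35N_t\alpha_{t'}\beta_{a'-t'}$ for $t'<t\le a'$. Now multiply by $\gamma_{a-a'}$ and sum over $a'\in\{t,\dots,a\}$.
\end{proof}

\begin{lemma}\label{lem:step}
If $0\le i<m$, then $\alpha_i/\alpha_{i+1}\le\frac1{280}$. If moreover $i\le t<d$ and $t\ge d/2-2m$, then
\[
\frac{\alpha_i}{\alpha_{i+1}}\cdot\frac{N_{t+1}}{N_t}\le\frac1{280}.
\]
\end{lemma}

\begin{proof}
The first ratio is at most $m/p\le1400^{-2}$. For the product, we distinguish two cases.
\begin{itemize}
\item Let $d\le1400m$. Since $\frac{i+1}{p+i}\le\frac{t+1}{p+t}$, the product is at most $2d/q\le\frac{2}{1400}$.
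\item Let $d>1400m$. Then $t+1\ge d/4$, and the product is at most
\[
\frac mp\cdot\frac{p+t+1}{t+1}\le\frac mp+\frac{4m}{d}\le\frac5{1400}.\qedhere
\]
\end{itemize}
\end{proof}

\begin{lemma}\label{lem:numerical}
The hypotheses of Theorem \ref{thm:main} imply hypothesis (3) of Theorem \ref{thm:criterion}.
\end{lemma}

\begin{proof}
Let $a=m-1$ and $D'=\binom{n+a}{a}$. Then $D\le(\nu/n)^aD'$, so $\nu D^2\le(\nu/n)^{2m-1}nD'^2$. For $i\ge2$, the inequalities $n_i\le n$ and $n\ge7m$ give
\[
\binom{n_i+d_i}{d_i}\ge\Big(1+\frac{n_i}{m}\Big)^{m-1}\ge\Big(1+\frac{7n_i}{n}\Big)^{m-1}\ge\Big(1+\frac{n_i}{n}\Big)^{3(m-1)}\ge\Big(1+\frac{n_i}{n}\Big)^{2m-1}.
\]
The product of these binomial coefficients is therefore at least $(\nu/n)^{2m-1}$. Setting $\Phi(d)=\binom{p+d}{d}/d^2$, it suffices to prove that
\[
\Phi(d)\ge20\cdot3^mm^2nD'^2.
\]

By \eqref{eq:pq}, we have $D'\le(3p)^a/a!$. Hence
\[
\frac1{D'^2}\binom{p+2a+1}{2a+1}\ge\frac{p\,(a!)^2}{9^a(2a+1)!}\ge\frac{n}{6m\cdot36^m},
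\]
and so $\Phi(2m-1)\ge nD'^2/(24m^3\,36^m)$. For $m\ge2$ we have $480\,m^5\,108^m\le(124\cdot108)^m\le\exp(10m)$. It is thus enough to show that $\Phi(d)\ge\exp(10m)\,\Phi(2m-1)$.

Put $\rho=n/m$. For $t\ge3$, the ratio
\[
\frac{\Phi(t+1)}{\Phi(t)}=\frac{p+t+1}{t+1}\Big(\frac t{t+1}\Big)^2
\]
is at least $1$. If also $t<3m$, then it is at least $\frac{p}{3m}\cdot\frac9{16}\ge\frac\rho{16}\ge\rho^{2/3}$. Let $\kappa=\lceil15m/\log\rho\rceil$. Then $d\ge2m-1+\kappa$, and $\kappa\le m$ because $\log\rho>15$. We conclude that
\[
\frac{\Phi(d)}{\Phi(2m-1)}\ge\rho^{2\kappa/3}\ge\exp(10m).\qedhere
\]
\end{proof}

\end{document}
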